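\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Hilbert transforms along space curves]
{Hilbert transforms along Lipschitz families of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $L^2$-boundedness of the truncated Hilbert transform along a variable curve $x+\gamma(x,t)$ in $\R^3$, where each curve has nonvanishing curvature and torsion, and the dependence on $x$ is Lipschitz with small norm. The Frenet frame may depend on all three variables. The same result holds for singular Radon transforms along Lipschitz families of submanifolds of type at most three, in every dimension and codimension.
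\end{abstract}

\maketitle

\section{introduction}

Let $\gamma:\R^3\times[-1,1]\to\R^3$ satisfy $\gamma(x,0)=0$, so that $t\mapsto x+\gamma(x,t)$ is a curve through $x$. For $0<\delta<1$, we define
\begin{equation}\label{defH}
H^\gamma_\delta f(x)=\int_{\delta<|t|<1}f(x+\gamma(x,t))\,\frac{dt}{t}.
\end{equation}
Our aim is to bound these operators on $L^2$, uniformly in $\delta$, when the curves have nonvanishing curvature and torsion but depend on $x$ only in a Lipschitz way.

This is the curved form, in three dimensions, of Stein's conjecture \cite{St}. The conjecture itself concerns the segments $\gamma(x,t)=tv(x)$, where $v$ is a unit vector field of small Lipschitz norm, and predicts a weak $L^2$ bound for the resulting operator.

Let us recall its present status. Stein and Street \cite{SS} treated real analytic fields. In the plane, Lacey and Li \cite{LL} gave a conditional result for $C^{1+\alpha}$ fields, and Bateman and Thiele \cite{BT} treated fields depending on one variable. The planar conjecture was proved in the recent preprint \cite{OA}. Long \cite{Lo} then obtained $L^p$ bounds for $2\le p<\infty$, the corresponding maximal inequality, and extensions to fields of hyperplanes. Li and Zhang \cite{LZ} proved maximal inequalities for certain fields of planes whose dimension is at least their codimension. None of these Lipschitz results covers curves in $\R^3$. To our knowledge the question for such curves has been open, with or without curvature.

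\bigskip

We answer it in the curved case.

\begin{theorem}\label{main}
For every $A\ge1$ there exists $\eps>0$ with the following property. Suppose that $\gamma$ is $C^4$ in $t$ and that, for all $x$ and $t$,
\begin{enumerate}
\item[\rm(i)] $|\partial_t^j\gamma(x,t)|\le A$ for $1\le j\le4$;
\item[\rm(ii)] $|\det(\partial_t\gamma,\partial_t^2\gamma,\partial_t^3\gamma)(x,0)|\ge A^{-1}$;
\item[\rm(iii)] $\|\partial_t^j\gamma(\cdot,t)\|_{\lip}\le\eps$ for $1\le j\le 3$.
\end{enumerate}
Then
\[
\sup_{0<\delta<1}\|H^\gamma_\delta f\|_2\lesssim_A\|f\|_2 .
\]
\end{theorem}

It follows by density that $H^\gamma_\delta f$ converges in $L^2$ as $\delta\to0$, for every $f\in L^2$. Theorem \ref{main} is the case $k=1$, $n=3$ of the next result, applied with a larger $A$. We call $K\in C^\infty(\R^k\setminus\{0\})$ a \emph{Calder\'on--Zygmund kernel} if it is homogeneous of degree $-k$ and has mean zero on the unit sphere.

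\begin{theorem}\label{general}
For $1\le k<n$ and $A\ge1$ there exists $\eps>0$ with the following property. Let $\gamma:\R^n\times\{t\in\R^k:|t|\le1\}\to\R^n$ be $C^4$ in $t$, with $\gamma(x,0)=0$. Suppose that, for all $x$ and $t$,
\begin{enumerate}
\item[\rm(i)] $|\partial_t^\alpha\gamma(x,t)|\le A$ for $1\le|\alpha|\le4$;
\item[\rm(ii)] $|\nabla_t\gamma(x,0)e|\ge A^{-1}$ and $\max_{1\le|\alpha|\le3}|\xi\cdot\partial_t^\alpha\gamma(x,0)|\ge A^{-1}$ for all unit vectors $e\in\R^k$ and $\xi\in\R^n$;
\item[\rm(iii)] $\|\partial_t^\alpha\gamma(\cdot,t)\|_{\lip}\le\eps$ for $1\le|\alpha|\le3$.
\end{enumerate}
Then for every Calder\'on--Zygmund kernel $K$ on $\R^k$,
\begin{equation}\label{goal}
\sup_{0<\delta<1}\bigg\|\int_{\delta<|t|<1}f(x+\gamma(x,t))K(t)\,dt\bigg\|_{L^2_x(\R^n)}\lesssim_{n,A,K}\|f\|_2 .
\end{equation}
\end{theorem}

\begin{remark}
Let $\gamma_0$ be a smooth space curve with $\gamma_0(0)=0$ and nonvanishing curvature and torsion, for instance a helix, and let $O:\R^3\to SO(3)$ be any Lipschitz map. After a dilation, Theorem \ref{main} applies to $\gamma(x,t)=\kappa\,O(x)\gamma_0(t)$ whenever $\kappa\|O\|_{\lip}$ is small in terms of $\gamma_0$. This is the same relation between length and Lipschitz norm as in Stein's conjecture. Another example is $tv_1(x)+t^2v_2(x)+t^3v_3(x)$, with bounded and uniformly independent fields $v_j$ of small Lipschitz norm.
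\end{remark}

\begin{remark}\label{sharp}
Both the smallness and the Lipschitz regularity in (iii) are needed.

(a) Let $\vartheta(t)=ce^{-1/t}$ for $t>0$ and $\vartheta(t)=0$ for $t\le0$, with $c>0$ small. For $|x_1|\le1$ put
\[
\gamma(x,t)=\big(t,\ (x_1+t)^2-x_1^2,\ (x_1+t)^3-x_1^3+\vartheta(t)\big),
\]
and extend $\gamma$ by replacing $x_1$ with a smooth compactly supported function of $x_1$. This family is smooth, has finite Lipschitz norms, and satisfies (i) and (ii) of Theorem \ref{main}. In the coordinates $(x_1,x_2-x_1^2,x_3-x_1^3)$, the operator \eqref{defH} agrees on $\{|x_1|\le1\}$ with a convolution. Its multiplier at $(0,0,\xi)$ is $\int_\delta^1(e^{i\xi\vartheta(t)}-1)\,dt/t$, which tends to $\log\delta$ as $\xi\to\infty$. So the conclusion fails, and shortening the interval of integration does not help.

(b) Let $\gamma=(t,t^2,t^3+tb(x))$, where $b=(x_3-x_1^3)/x_1$ on the set
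\[
S=\{|x_1+1/2|\le1/10,\ |x_3-x_1^3|\le\kappa\}.
\]
For $0<\alpha<1$, we can extend $b$ with $\|b\|_{C^\alpha}\lesssim\kappa^{1-\alpha}$, which is as small as we wish. Every curve issuing from $S$ crosses the $x_2$-axis. Let $d$ be the distance to this axis. The function equal to $(d\log(1/d))^{-1}$ on $\{d<1/10,\ |x_2|<2\}$ and to $0$ elsewhere is in $L^2$, but \eqref{defH} diverges on $S\cap\{|x_2|<1\}$ for small $\delta$.
\end{remark}

\begin{remark}\label{barrier}
Let $u$ be bounded and Lipschitz. For small $r>0$, Theorem \ref{main} applies to
\[
\gamma(x,t)=\big(t,\ t^2,\ t^3+r^{4/3}u(x_1/r)\,t\big).
\]
Rescale $(t,x_1,x_2,x_3)$ by $(r,r,r,r^{7/3})$ and let $r\to0$. We obtain an $L^2$ bound, independent of $u$ and of the truncations, for the Hilbert transform along the planar field $(1,u(x_1))$. By an observation of Coifman and El Kohen (see \cite{CSWW}), this bound is equivalent to the $L^2$ bound for Carleson's operator. This explains why Carleson's theorem enters our proof.

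Now append the coordinate $t^4+r^{8/3}\tilde u(x_1/r,x_3/r^{7/3})\,t$ and rescale $x_4$ by $r^{11/3}$. The same limit shows that Theorem \ref{general} with type four in place of type three would imply Stein's conjecture for all fields $(1,u(x_1),\tilde u(x_1,x_2))$ in $\R^3$, which as far as we know is open. We do not treat type four, exponents $p\neq2$, or the maximal operator.
\end{remark}

\bigskip

We next describe the earlier results in the presence of curvature.

When $\gamma$ does not depend on $x$, the Fourier transform is available and the theory is classical; see Stein and Wainger \cite{SW}.

When $\gamma$ depends smoothly on $x$, the $L^2$ theory of variable plane curves goes back to Nagel, Stein and Wainger \cite{NSW}. Phong and Stein \cite{PS} treated hypersurfaces with rotational curvature. Christ, Nagel, Stein and Wainger \cite{CNSW} obtained $L^p$ bounds, $1<p<\infty$, under a general finite type condition. Their condition is expressed through iterated Lie brackets, and their proof differentiates $\gamma$ many times in $x$.

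When $\gamma$ is rough in $x$, the closest results concern plane curves with one variable coefficient. For the curves $(t,u(x)|t|^\alpha)$ with $\alpha>0$, $\alpha\ne1$, Guo, Hickman, Lie and Roos \cite{GHLR} proved $L^p$ bounds for all $1<p<\infty$ if $u$ is a measurable function of $x_1$. Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} did so for the truncated operator if $u$ is a function of both variables with small Lipschitz norm. In these families the tangent at $t=0$ has a fixed direction.

\bigskip

Let us explain what is new in the proof. The outline is the one used for plane curves in \cite{GHLR,DGTZ,LY}. One reduces to a single frequency $\lambda$, simplifies the curve at small scales $|t|\simeq r$, and proves decay at large scales. For the first step we need a higher dimensional $L^2$ version of the Littlewood--Paley diagonalization of \cite[Theorem 1.1]{DGTZ}, which we deduce from the commutator theorem of Calder\'on, Coifman and Meyer. The other two steps require different arguments from those in the plane.

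At the scales $r\le\rho=\lambda^{-1/3}$, we cannot freeze the tangent. We cut space into tubes of length $\rho$ and radius $\rho^2$ which follow the tangent field. On each tube the tangent may be replaced by a function of one variable, at a total cost of $\lambda\rho^3=1$, and then Carleson's theorem applies. No curvature is used here.

At the scales $r>\lambda^{-1/3}$, the planar arguments obtain decay from local smoothing, which treats the coefficient as an arbitrary measurable parameter. That is impossible here: if $\vartheta=0$ in Remark \ref{sharp}(a), then $e^{i\lambda(x_3-x_1^3)}$ is constant along the curves. The decay has to come from the smallness of the Lipschitz norm. On the other hand, the tangent varies by $\eps r$ over a distance $r$, and this displaces the curves by $\eps r^2$, far more than the torsion term $r^3$. We therefore compare only curves which meet, and follow their relative motion. This leads to the phase
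\[
uv+v\,a(u)+u\,b(v),
\]
where $uv$ comes from the torsion, and $a$ and $b$ are small Lipschitz functions. The phase is too rough for integration by parts. We estimate the corresponding operator in Lemma \ref{key}, which is a fractal uncertainty principle for two Lipschitz curves, of the kind studied by Dyatlov and Jin \cite{DJ2} and by Backus, Leng and Tao \cite{BLT}. We prove it directly by adapting the submultiplicativity argument of \cite{DJ1}; see also \cite[Lemma 4.6]{Dy}. The resulting decay begins at $r=\lambda^{-1/3}$, exactly where the argument for small scales ends.

\bigskip

In Section \ref{s:gamma} we put $\gamma$ in graph form. Section \ref{s:lip} deals with Lipschitz changes of variables, and Section \ref{s:key} with the key Lemma \ref{key}. In Section \ref{s:main} we derive Theorem \ref{general} from two lemmas, one for the small scales and one for the large scales. These are proved in Sections \ref{s:small} and \ref{s:large}.

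\bigskip

The implicit constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $n$, $A$ and $K$. They do not depend on $\eps$, with one exception pointed out in Section \ref{s:main}. We write $\|\cdot\|_{\lip}$ for the best Lipschitz constant, $\|\cdot\|$ for the operator norm on $L^2$, and $\fint$ for an average. The letters $r$ and $\lambda$ denote integer powers of $2$ from now on.

\section{some properties of $\gamma$}\label{s:gamma}

Let $\gamma$ be as in Theorem \ref{general}, and put $m=n-k$. Since $|\gamma|\lesssim1$, the values of the operator on a unit cube involve $f$ only on a bounded neighborhood of that cube. It therefore suffices to prove \eqref{goal} with the norm on the left taken over a closed unit cube $Q_0$, uniformly in $Q_0$.

Let $x_0$ be the center of $Q_0$. We compose $\gamma(\cdot,t)$ with the nearest point projection onto $Q_0$. This preserves the hypotheses and allows us to assume that
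\begin{equation}\label{osc}
|\partial_t^\alpha\gamma(x,t)-\partial_t^\alpha\gamma(x',t)|\lesssim\eps\min\{1,|x-x'|\},\qquad|\alpha|\le3 .
\end{equation}
After a rotation, the range of $\nabla_t\gamma(x_0,0)$ is $\R^k\times\{0\}$. We write $x=(y,z)$ and $\gamma=(\gamma^1,\gamma^2)$ according to $\R^n=\R^k\times\R^m$.

\begin{lemma}\label{graph}
If $\eps$ is small, there is $c\simeq1$ such that each $\gamma^1(x,\cdot)$ has a local inverse $\beta(x,\cdot)$ on $\{|t|\le c\}$, with $\beta(x,0)=0$ and with uniformly bounded derivatives up to order four. The function $\Gamma(x,t)=\gamma^2(x,\beta(x,t))$ satisfies $\Gamma(x,0)=0$ and has the following properties.
\begin{enumerate}
\item[\rm(i)] $|\partial_t^\alpha\Gamma(x,t)|\lesssim1$ for $|\alpha|\le4$.
\item[\rm(ii)] $|\partial_t^\alpha\Gamma(x,t)-\partial_t^\alpha\Gamma(x',t)|\lesssim\eps\min\{1,|x-x'|\}$ for $1\le|\alpha|\le3$. In particular, $\|\Gamma(\cdot,t)\|_{\lip}\lesssim\eps|t|$.
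\item[\rm(iii)] $\R^m\setminus\{0\}$ is a disjoint union of $O(1)$ measurable cones $\mathcal C$. For each of them there are $j\in\{2,3\}$, a unit vector $e\in\R^k$ and a vector $\nu\in\R^m$ with $|\nu|\lesssim1$, such that
\[
|\eta\cdot\nu|\gtrsim|\eta|\ \ \text{for }\eta\in\mathcal C,\qquad
(e\cdot\nabla_t)^j\Gamma(x,t)=\nu+O(\eps+|t|)\ \ \text{for all }x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nabla_t\gamma^1(x,t)=\nabla_t\gamma^1(x_0,0)+O(\eps+|t|)$, and the first matrix on the right has a bounded inverse. The inverse function theorem gives $\beta$ and (i). By \eqref{osc},
\[
|\beta(x,t)-\beta(x',t)|\lesssim|\gamma^1(x',\beta(x',t))-\gamma^1(x,\beta(x',t))|\lesssim\eps\min\{1,|x-x'|\}.
\]
Each $\partial_t^\alpha\Gamma$ is a rational function of the $t$-derivatives of $\gamma$ of order at most $|\alpha|$, evaluated at $(x,\beta(x,t))$, whose denominator is a power of $\det\nabla_t\gamma^1$. So (ii) follows from \eqref{osc} and the bounds on the derivatives of $\gamma$.

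For (iii), note that $\nabla_t\Gamma(x_0,0)=0$ and $\gamma^2(x_0,t)=\Gamma(x_0,\gamma^1(x_0,t))$. Let $\eta\in\R^m$ be a unit vector. Hypothesis (ii) with $\xi=(0,\eta)$ and the chain rule give
\[
\max_{2\le|\alpha|\le3}|\eta\cdot\partial_t^\alpha\Gamma(x_0,0)|\gtrsim1 .
\]
By polarization, there are $j\in\{2,3\}$ and a unit vector $e$ such that $\nu=(e\cdot\nabla_t)^j\Gamma(x_0,0)$ satisfies $|\eta\cdot\nu|\gtrsim1$. The same choice works on a cap of radius $\simeq1$ about $\eta$, and $O(1)$ such caps cover the sphere. The last assertion follows from (i) and (ii).
\end{proof}

\section{Lipschitz changes of variables}\label{s:lip}

For a map $\Phi:\R^m\to\R^m$, we write $[\Phi]=\|\Phi-\id\|_{\lip}$.

\begin{lemma}\label{basic}
Suppose that $[\Phi],[\Phi']\le1/2$.
\begin{enumerate}
\item[\rm(i)] $\Phi$ is a bi-Lipschitz bijection, its Jacobian is $1+O([\Phi])$, and $\|f\circ\Phi\|_2\simeq\|f\|_2$. Moreover, $[\Phi^{-1}]\le2[\Phi]$ and $[\Phi\circ\Phi']\le2[\Phi]+[\Phi']$.
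\item[\rm(ii)] $\|f\circ\Phi-f\circ\Phi'\|_2\lesssim\|\Phi-\Phi'\|_\infty\|\nabla f\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the contraction principle and the change of variables formula. For (ii), differentiate $f\circ((1-\theta)\Phi+\theta\Phi')$ in $\theta$, and apply (i) to each of the maps $(1-\theta)\Phi+\theta\Phi'$, $0\le\theta\le1$.
\end{proof}

We shall use the following classical theorem.

\begin{lemma}[\cite{Ca,CM}]\label{comm}
Let $P$ be a Fourier multiplier on $\R^m$ whose symbol satisfies $|\partial^\alpha p(\eta)|\le C_\alpha(1+|\eta|)^{1-|\alpha|}$ for all $\alpha$. Then
\[
\|P(af)-aPf\|_2\le C\|a\|_{\lip}\|f\|_2,
\]
where $C$ depends only on $m$ and on finitely many $C_\alpha$.
\end{lemma}

Let $P_\lambda$, $\lambda\ge1$, be smooth Littlewood--Paley operators on $\R^m$ with real symbols and $\sum_\lambda P_\lambda^2=I$. The symbol of $P_1$ is supported in $\{|\eta|\le2\}$, and for $\lambda>1$ that of $P_\lambda$ is supported in $\{\lambda/2\le|\eta|\le2\lambda\}$. Let $\Pi_\lambda$ be the orthogonal projection onto the functions with Fourier support in the corresponding set. On $\R^n$, these operators act in the variable $z$.

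\begin{lemma}\label{diag}
Suppose that $\Phi-\id$ is bounded and $[\Phi]\le1/2$. Then the operator $Uf=f\circ\Phi$ satisfies
\[
\Big\|U-\sum_\lambda P_\lambda UP_\lambda\Big\|\lesssim[\Phi].
\]
\end{lemma}

\begin{proof}
Let $S=\sum_\lambda\omega_\lambda P_\lambda$, where the $\omega_\lambda$ are independent random signs. Then $\mathbb E\,S^2=I$ and $\mathbb E\,SUS=\sum_\lambda P_\lambda UP_\lambda$. So the operator to be estimated is $\mathbb E\,S(SU-US)$, and it suffices to prove that
\begin{equation}\label{SU}
\|SU-US\|\lesssim[\Phi]
\end{equation}
for every choice of signs. Mollifying $\Phi$ does not increase $[\Phi]$, and the corresponding operators converge strongly to $U$ by Lemma \ref{basic}. We may therefore assume that $\phi=\Phi-\id$ has bounded derivatives of all orders.

For $0\le\theta\le1$, put
\[
\Phi_\theta=\id+\theta\phi,\qquad U_\theta f=f\circ\Phi_\theta,\qquad V_\theta=(\phi\circ\Phi_\theta^{-1})\cdot\nabla .
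\]
On Schwartz functions we have $\partial_\theta U_\theta=U_\theta V_\theta$, and hence
\[
USU^{-1}-S=\int_0^1U_\theta(V_\theta S-SV_\theta)U_\theta^{-1}\,d\theta .
\]
Each coefficient $a$ of $V_\theta$ satisfies $\|a\|_{\lip}\le2[\Phi]$, and
\[
aS\partial_if-S(a\partial_if)=\big(aS\partial_if-S\partial_i(af)\big)+S\big((\partial_ia)f\big).
\]
Lemma \ref{comm} applies to $S\partial_i$, uniformly in the signs. Thus $\|V_\theta S-SV_\theta\|\lesssim[\Phi]$, and \eqref{SU} follows.
\end{proof}

\section{a key oscillatory estimate}\label{s:key}

The goal of this section is Lemma \ref{key}. We begin with a discrete version. Let $0<\eps_1<1$. For an integer $M\ge1$, let $\mathcal N(M)$ be the supremum of the $\ell^2$ operator norms of the matrices
\begin{equation}\label{matrix}
\Big(\exp\Big(\frac{2\pi i}{M}\big(pq+q\,a(p)+p\,b(q)\big)\Big)\Big)_{0\le p,q<M},
\end{equation}
taken over all $a,b:\R\to\R$ with $\|a\|_{\lip},\|b\|_{\lip}\le\eps_1$. Note that
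\begin{equation}\label{XY}
pq+q\,a(p)+p\,b(q)=X(p)\cdot Y(q),\qquad X(p)=(p+a(p),\,p),\quad Y(q)=(q,\,b(q)).
\end{equation}
For any $p_0\in\R$ and $\ell>0$, the function $p\mapsto\ell^{-1}(X(p_0+\ell p)-X(p_0))$ has the same form as $X$, with the same bound on $\|a\|_{\lip}$. The analogous statement holds for $Y$.

\begin{lemma}\label{submult}
For all integers $L,M\ge1$, we have $\mathcal N(LM)\le e^{6\pi}\mathcal N(L)\mathcal N(M)$.
\end{lemma}

\begin{proof}
Consider a matrix \eqref{matrix} of size $LM$. Adding constants to $a$ and $b$ multiplies its columns and rows by unimodular numbers, so we may assume that $a(0)=b(0)=0$. Write $p=Mp_1+p_2$ and $q=Lq_1+q_2$, where $0\le p_1,q_2<L$ and $0\le p_2,q_1<M$. Put
\[
X_{p_1}(p_2)=X(p)-X(Mp_1),\qquad Y_{q_1}(q_2)=Y(q)-Y(Lq_1).
\]
Then
\begin{equation}\label{four}
\begin{split}
\frac{X(p)\cdot Y(q)}{LM}
={}&\frac1L\,\frac{X(Mp_1)}{M}\cdot Y_{q_1}(q_2)+\frac{X(Mp_1)\cdot Y(Lq_1)}{LM}\\
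&+\frac1M\,X_{p_1}(p_2)\cdot\frac{Y(Lq_1)}{L}+\frac{X_{p_1}(p_2)}{M}\cdot\frac{Y_{q_1}(q_2)}{L}.
\end{split}
\end{equation}

If we omit the last term, the matrix becomes a composition of three operators. The first acts for each fixed $q_1$ from the variable $q_2$ to the variable $p_1$, by a matrix \eqref{matrix} of size $L$. The second multiplies by a unimodular function of $(p_1,q_1)$. The third acts for each fixed $p_1$ from $q_1$ to $p_2$, by a matrix \eqref{matrix} of size $M$. The composition has norm at most $\mathcal N(L)\mathcal N(M)$.

The last term of \eqref{four} has the form $\alpha_1(p)\beta_1(q)+\alpha_2(p)\beta_2(q)$, with $|\alpha_1|\le2$ and $|\alpha_2|,|\beta_1|,|\beta_2|\le1$. Expand its exponential in a power series. Each term of the series multiplies rows and columns by bounded factors, and the total cost is at most $e^{2\pi(2+1)}$.
\end{proof}

\begin{lemma}\label{key}
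There is an absolute constant $\eps_1>0$ with the following property. Let $a,b:[-1,1]\to\R$ satisfy $\|a\|_{\lip},\|b\|_{\lip}\le\eps_1$, and let $\mu\in\R\setminus\{0\}$. Then
\[
\bigg\|\int_{-1}^1e^{i\mu(uv+v\,a(u)+u\,b(v))}F(v)\,dv\bigg\|_{L^2_u([-1,1])}\lesssim|\mu|^{-1/4}\|F\|_{L^2([-1,1])}.
\]
\end{lemma}

\begin{proof}
Fix an integer $L$ with $L^{1/4}\ge2e^{6\pi}$, and put $\eps_1=(4\pi L^2)^{-1}$. If $M=L$ and $a(0)=b(0)=0$, the entries of \eqref{matrix} differ from those of the Fourier matrix $(e^{2\pi ipq/L})$ by at most $4\pi\eps_1L=L^{-1}$. Hence $\mathcal N(L)\le\sqrt L+1\le2\sqrt L$. By Lemma \ref{submult} and induction,
\begin{equation}\label{discrete}
\mathcal N(M)\le M^{3/4}\quad\text{whenever $M$ is a power of $L$}.
\end{equation}

We now pass to integrals. Extend $a$ and $b$ to $\R$ with the same Lipschitz norms. By complex conjugation and the trivial bound, we may assume that $\mu\ge2\pi$. Let $M$ be the largest power of $L$ with $2\pi M\le\mu$, and put $\ell=(2\pi M/\mu)^{1/2}\simeq1$. It suffices to estimate
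\[
\iint e^{i\mu X(u)\cdot Y(v)}F_1(u)F_2(v)\,du\,dv
\]
when $F_1$ and $F_2$ are supported in intervals of length $\ell$.

Write $u=u_0+\ell p/M$ and $v=v_0+\ell q/M$, where $0\le p,q<M$ are integers and $u_0,v_0$ range over intervals of length $\ell/M$. We have $\mu\ell^2/M^2=2\pi/M$. By the observation following \eqref{XY}, for fixed $u_0$ and $v_0$ the kernel is a matrix \eqref{matrix}, up to unimodular factors in its rows and columns. Apply \eqref{discrete}, and then the Cauchy--Schwarz inequality in $u_0$ and $v_0$. This bounds the integral by
\[
M^{3/4}\,\frac{\ell}{M}\,\|F_1\|_2\|F_2\|_2\lesssim\mu^{-1/4}\|F_1\|_2\|F_2\|_2 .\qedhere
\]
\end{proof}

\section{the proof of the main theorems}\label{s:main}

We prove Theorem \ref{general}, which contains Theorem \ref{main}. Let $r_0$ be the largest power of $2$ not exceeding $\eps$. Let $\varphi$ be a smooth function on $\R^k$ which equals $1$ on $\{|t|\le1\}$ and vanishes outside $\{|t|\le2\}$. For $r\le r_0$, define
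\[
K_r(t)=K(t)\big(\varphi(t/r)-\varphi(2t/r)\big),\qquad
T_rf(x)=\int_{\R^k}f(y+t,\,z+\Gamma(x,t))K_r(t)\,dt,
\]
and put $T=\sum_{\delta\le r\le r_0}T_r$. We shall prove that, for some $N_0=N_0(k)\ge1$ and all Calder\'on--Zygmund kernels,
\begin{equation}\label{graphgoal}
\|T\|\lesssim\|K\|_{C^{N_0}(S^{k-1})},
\end{equation}
with a constant independent of $\delta$ and $K$.

Let us first check that \eqref{graphgoal} implies \eqref{goal}. For fixed $t$, composition with either $x+\gamma(x,t)$ or $(y+t,z+\Gamma(x,t))$ is uniformly bounded on $L^2$. By Minkowski's inequality, we may thus discard any part of the kernel which has an integrable majorant independent of $x$.

First discard those $t$ in \eqref{goal} which lie outside $\beta(x,\{|s|\le2r_0\})$. They satisfy $|t|\gtrsim r_0$, so this costs a constant depending on $\eps$. That is harmless, since $\eps$ will be fixed in terms of $n$ and $A$. In the remaining part substitute $t=\beta(x,s)$. Then $|t|\simeq|s|$, and with $E(x)=\nabla_s\beta(x,0)$ we have
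\[
K(\beta(x,s))\,|\det\nabla_s\beta(x,s)|=K^x(s)+O(|s|^{1-k}),\qquad K^x(s)=K(E(x)s)\,|\det E(x)|.
\]
Replacing the sharp truncations by those in $T$ changes the kernel only where $|s|\simeq\delta$ or $|s|\simeq r_0$, at a bounded cost. We are left with the operator $T$ built from $K^x$ instead of $K$.

The integrals of $K^x$ over annuli are integrals of $K$ over elliptical annuli, and so they are bounded. Hence $K^x$ has mean zero on the sphere. Expand it there in spherical harmonics. The coefficients decay faster than any power of the degree, uniformly in $x$, while the $C^{N_0}$ norms of the harmonics grow polynomially. (If $k=1$, there is only one term.) So \eqref{goal} follows from \eqref{graphgoal}.

\medskip

We turn to \eqref{graphgoal}, and normalize $\|K\|_{C^{N_0}(S^{k-1})}=1$. For fixed $y$ and $t$, the map $\Phi(z)=z+\Gamma((y,z),t)$ satisfies $[\Phi]\lesssim|t|$. Lemma \ref{diag} and Minkowski's inequality give
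\begin{equation}\label{offdiag}
\Big\|T-\sum_\lambda P_\lambda TP_\lambda\Big\|\lesssim\int_{|t|\le1}|t|\,|K(t)|\,dt\lesssim1 .
\end{equation}
Since $\sum_\lambda\|P_\lambda f\|_2^2=\|f\|_2^2$, duality and the Cauchy--Schwarz inequality give
\begin{equation}\label{ondiag}
\Big\|\sum_\lambda P_\lambda TP_\lambda\Big\|\le\sup_{\lambda}\|\Pi_\lambda T\Pi_\lambda\| .
\end{equation}
For fixed $\lambda$, we split the scales at $r=\lambda^{-1/3}$ and use the following two lemmas.

\begin{lemma}\label{small}
Let $r_1\le\rho\le r_0$ be powers of $2$, and suppose that $\lambda\rho^3\le1$. Then
\[
\Big\|\sum_{r_1\le r\le\rho}T_r\Pi_\lambda\Big\|\lesssim1 .
\]
\end{lemma}

\begin{lemma}\label{large}
Let $\eps$ be sufficiently small in terms of $n$ and $A$. If $r\le r_0$ and $\lambda r^3>1$, then
\[
\|\Pi_\lambda T_r\|\lesssim(\lambda r^3)^{-1/32}+r^{1/32}.
\]
\end{lemma}

The second term in Lemma \ref{large} does not decay in $\lambda$, but we only need it to be summable in $r$. Indeed, the two lemmas give
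\[
\|\Pi_\lambda T\Pi_\lambda\|\lesssim1+\sum_{\lambda^{-1/3}<r\le1}\big((\lambda r^3)^{-1/32}+r^{1/32}\big)\lesssim1 .
\]
Together with \eqref{offdiag} and \eqref{ondiag}, this proves \eqref{graphgoal}, and hence Theorem \ref{general}.

\section{Proof of Lemma \ref{small}}\label{s:small}

We use the theorem of Carleson and Hunt for $k=1$, and that of Sj\"olin for $k\ge2$.

\begin{lemma}[\cite{Car,Hu,Sj}]\label{sjolin}
For a Calder\'on--Zygmund kernel $K$ and a Schwartz function $h$ on $\R^k$, put
\[
\mathcal C_Kh(y)=\sup_{\xi\in\R^k}\bigg|\mathrm{p.v.}\int h(y+t)e^{i\xi\cdot t}K(t)\,dt\bigg| .
\]
Then $\|\mathcal C_Kh\|_2\le C_k\|K\|_{C^{N_0}(S^{k-1})}\|h\|_2$ for some $N_0=N_0(k)$.
\end{lemma}

The stated dependence on $K$ follows from the boundedness for each $K$ by the Banach--Steinhaus theorem.

Write $\widetilde T=\sum_{r_1\le r\le\rho}T_r$. Its kernel is $\widetilde K(t)=K(t)(\varphi(t/\rho)-\varphi(2t/r_1))$. Applying Fourier inversion to $\varphi$, we see that
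\begin{equation}\label{trunc}
\sup_{\xi}\bigg|\int h(y+t)e^{i\xi\cdot t}\widetilde K(t)\,dt\bigg|\lesssim\mathcal C_Kh(y).
\end{equation}

Partition $\R^n$ into cubes $Q$ of side $\rho$ with centers $x_Q$, and put $L_Q=\nabla_t\Gamma(x_Q,0)$. Partition each $Q$ further into the plates
\[
B=\{(y,z)\in Q:\ z-L_Qy-\zeta\in[0,\rho^2)^m\},\qquad\zeta\in\rho^2\Z^m .
\]
For a large constant $C$, let
\[
B^*=\{x=(y,z):\ |x-x_Q|\le C\rho,\ |z-L_Qy-\zeta|\le C\rho^2\}.
\]
A given point lies in $B^*$ for $O(1)$ cubes $Q$, and for $O(1)$ values of $\zeta$ for each of them. So the sets $B^*$ have bounded overlap.

Fix $B$. Let $q(t)$ be the quadratic term in the Taylor expansion of $\Gamma(x_Q,\cdot)$ at $0$, and put
\[
L_B(y)=\nabla_t\Gamma\big((y,L_Qy+\zeta),0\big),\qquad\Gamma_B(y,t)=L_B(y)t+q(t).
\]
Define, on all of $\R^n$,
\[
T_Bf(y,z)=\int f(y+t,\,z+\Gamma_B(y,t))\widetilde K(t)\,dt .
\]
Taking the Fourier transform in $z$, we obtain
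\[
\widehat{T_Bf}(y,\eta)=\int\widehat f(y+t,\eta)\,e^{i\eta\cdot L_B(y)t}\,e^{i\eta\cdot q(t)}\widetilde K(t)\,dt .
\]
Now $q(t)=q(y+t)-q(y)-\nabla q(y)t$. By \eqref{trunc}, the last integral is therefore $O(\mathcal C_Kh_\eta(y))$, where $h_\eta=e^{i\eta\cdot q}\widehat f(\cdot,\eta)$. Lemma \ref{sjolin} and Plancherel's theorem yield
\begin{equation}\label{model}
\|T_B\|\lesssim1 .
\end{equation}

It remains to compare $\widetilde T$ with $T_B$ on $B$. For $x\in B$ and $|t|\le2\rho$, Lemma \ref{graph} gives
\[
|\Gamma(x,t)-\Gamma_B(y,t)|\lesssim\rho^2|t|+\rho|t|^2+|t|^3\lesssim\rho^2|t|,\qquad
|\Gamma(x,t)-L_Qt|\lesssim\rho^2 .
\]
Consequently, for fixed $t$ and $0\le\theta\le1$, the map
\[
x\mapsto\big(y+t,\ z+(1-\theta)\Gamma_B(y,t)+\theta\Gamma(x,t)\big)
\]
sends $B$ into $B^*$. By Lemma \ref{basic}(i) in the variable $z$, it distorts measure by a bounded factor. Differentiating in $\theta$, we find
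\[
\|\widetilde Tf-T_Bf\|_{L^2(B)}\lesssim\rho^2\int_{|t|\le2\rho}|t|\,|K(t)|\,dt\ \|\nabla_zf\|_{L^2(B^*)}\lesssim\rho^3\|\nabla_zf\|_{L^2(B^*)} .
\]
Moreover, the values of $T_Bf$ on $B$ involve $f$ only on $B^*$. By \eqref{model},
\[
\|\widetilde Tf\|_{L^2(B)}\lesssim\|f\|_{L^2(B^*)}+\rho^3\|\nabla_zf\|_{L^2(B^*)} .
\]
We square and sum over $B$. If $f=\Pi_\lambda f$, the result is $\|\widetilde Tf\|_2\lesssim(1+\lambda\rho^3)\|f\|_2$, which proves Lemma \ref{small}.

\section{Proof of Lemma \ref{large}}\label{s:large}

Put
\begin{equation}\label{defN}
N=\min\{\lambda r^3,\ r^{-1}\}^{1/4}.
\end{equation}
Fix one of the cones $\mathcal C$ of Lemma \ref{graph}(iii), together with its $j$, $e$ and $\nu$. Let $\Pi$ be the projection onto the functions whose frequencies in $z$ lie in $\mathcal C\cap\{\lambda/2\le|\eta|\le2\lambda\}$. It suffices to show that $\|\Pi T_r\|\lesssim N^{-1/8}$. Since $\|T_r\|\lesssim1$, we may assume that $N$ is large.

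We first reduce to curves. Choose coordinates in $\R^k$ so that $e$ is the first basis vector. Fix $y',t'\in\R^{k-1}$ with $|t'|\le2r$, and for real $s$ and $t$ put
\[
G(s,z,t)=\Gamma\big((s,y',z),(t,t')\big),\qquad\psi(t)=r^{k-1}K_r(t,t').
\]
The function $\psi$ is supported in $[-2r,2r]$, with $|\psi|\lesssim r^{-1}$ and $|\psi'|\lesssim r^{-2}$. By Minkowski's inequality in $t'$ and Fubini's theorem in $y'$, it is enough to prove that $\|\Pi R\|\lesssim N^{-1/8}$ on $L^2(\R^{1+m})$, where
\[
Rf(s,z)=\int f(s+t,\,z+G(s,z,t))\psi(t)\,dt .
\]
Equivalently, we must show that
\begin{equation}\label{adjoint}
\|R^*g\|_2^2\lesssim N^{-1/4}\|g\|_2^2\quad\text{whenever }g=\Pi g .
\end{equation}

Dots will denote derivatives of $G$ in its last variable. For $|t|\le10r$, Lemma \ref{graph} and the inequality $r\le\eps$ give
\begin{equation}\label{G}
\begin{gathered}
|\dot G|+|\ddot G|+|\dddot G|\lesssim1,\qquad \partial_t^jG=\nu+O(\eps),\\
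\|G(\cdot,\cdot,t)\|_{\lip}\lesssim r,\qquad
\|\dot G(\cdot,\cdot,t)\|_{\lip}+\|\ddot G(\cdot,\cdot,t)\|_{\lip}\lesssim\eps .
\end{gathered}
\end{equation}
Write $g_s=g(s,\cdot)$ and $Z^s_t(z)=z+G(s,z,t-s)$. The curve issuing from $(s,z)$ is the graph of $t\mapsto Z^s_t(z)$, and $[Z^s_t]\lesssim r$. By Lemma \ref{basic},
\[
R^*g(t,\cdot)=\int\overline{\psi(t-s)}\,\big(g_s\circ(Z^s_t)^{-1}\big)\,(1+O(r))\,ds .
\]
Expanding the square and changing variables, we obtain
\[
\|R^*g\|_2^2=\iint\Lambda(s,s')\,ds\,ds'+O(r\|g\|_2^2),
\]
where
\[
\Lambda(s,s')=\int\overline{\psi(t-s)}\,\psi(t-s')\,\big\langle g_s\circ(Z^s_t)^{-1}\circ Z^{s'}_t,\ g_{s'}\big\rangle\,dt .
\]
We have $|\Lambda(s,s')|\lesssim r^{-1}\|g_s\|_2\|g_{s'}\|_2$, and $\Lambda(s,s')=0$ unless $|s-s'|\le4r$. By Schur's test, the region $|s-s'|\le r/N$ contributes $O(N^{-1}\|g\|_2^2)$. For the same reason, \eqref{adjoint} will follow from
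\begin{equation}\label{twoslice}
|\Lambda(s,s')|\lesssim N^{-1/4}r^{-1}\|g_s\|_2\|g_{s'}\|_2,\qquad r/N\le|s-s'|\le4r .
\end{equation}

The rest of this section proves \eqref{twoslice}. After a translation and a normalization, we have $s=0$, $s'=\sigma$ and $\|g_0\|_2=\|g_\sigma\|_2=1$. Define
\[
\Theta_t=(Z^\sigma_t)^{-1}\circ Z^0_t,\qquad
w(t,z)=\dot G(0,z,t)-\dot G(\sigma,\Theta_tz,t-\sigma),\qquad
\Psi_{t,\tau}=\Theta_{t+\tau}^{-1}\circ\Theta_t .
\]
The curves issuing from $(0,z)$ and $(\sigma,\Theta_tz)$ meet at time $t$, and $w(t,z)$ is their relative velocity at that time. By Lemma \ref{basic}, we have $[\Theta_t]\lesssim r$ and $[\Psi_{t,\tau}]\lesssim r$.

\begin{lemma}\label{geometry}
The following hold for $|t|\le2r$ and $|\tau|\le r$.
\begin{enumerate}
\item[\rm(i)] $|w|\lesssim|\sigma|$, $\ \|w(t,\cdot)\|_{\lip}\lesssim1$ and $\|w(\cdot,z)\|_{\lip}\lesssim|\sigma|$.
\item[\rm(ii)] If $j=2$, then $w=\sigma\nu+O(\eps|\sigma|)$. If $j=3$, then $t\mapsto w(t,z)-t\sigma\nu$ has Lipschitz norm $O(\eps|\sigma|)$.
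\item[\rm(iii)] The point $z^*=\Psi_{t,\tau}z$ satisfies $|z^*-z|\lesssim|\sigma\tau|$ and
\begin{equation}\label{implicit}
z^*=z-\tau w(t,z)-\big(G(0,z^*,t+\tau)-G(0,z,t+\tau)\big)+O(|\sigma|\tau^2).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z'=\Theta_tz$. Since $Z^\sigma_tz'-Z^\sigma_tz=Z^0_tz-Z^\sigma_tz=O(|\sigma|)$, we have $|z'-z|\lesssim|\sigma|$. By \eqref{G}, this gives $|w|\lesssim|\sigma|$. The Lipschitz bound for $w(t,\cdot)$ is also immediate from \eqref{G}.

Consider the separation $F(\tau)=Z^0_{t+\tau}z-Z^\sigma_{t+\tau}z'$ of the two curves. We have $F(0)=0$, $F'(0)=w(t,z)$ and
\[
F''(\tau)=\ddot G(0,z,t+\tau)-\ddot G(\sigma,z',t+\tau-\sigma)=O(|\sigma|).
\]
Thus $F(\tau)=\tau w(t,z)+O(|\sigma|\tau^2)=O(|\sigma\tau|)$. By the definitions,
\[
Z^0_{t+\tau}z^*=Z^\sigma_{t+\tau}z'=Z^0_{t+\tau}z-F(\tau),
\]
which proves (iii). In the same way $Z^\sigma_{t+\tau}(\Theta_{t+\tau}z)-Z^\sigma_{t+\tau}z'=F(\tau)$, so that $t\mapsto\Theta_tz$ has Lipschitz norm $O(|\sigma|)$.

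Now write
\[
w(t,z)=\sigma\int_0^1\ddot G(0,z,t-\theta\sigma)\,d\theta+\big(\dot G(0,z,t-\sigma)-\dot G(\sigma,\Theta_tz,t-\sigma)\big).
\]
By \eqref{G} and the two bounds just proved for $\Theta_tz$, the last bracket has size $O(\eps|\sigma|)$ and Lipschitz norm $O(\eps|\sigma|)$ in $t$. Applying \eqref{G} to the integral and to its derivative in $t$, we obtain the rest of (i) and (ii).
\end{proof}

We shall average over times of length
\begin{equation}\label{Delta}
\Delta=\frac{N}{\lambda r^{j-2}|\sigma|},\qquad\text{so that}\qquad\frac\Delta r\le\frac{N^2}{\lambda r^3}\le N^{-2}.
\end{equation}
Write $\Lambda(0,\sigma)=\int W(t)I(t)\,dt$, where
\[
W(t)=\overline{\psi(t)}\psi(t-\sigma),\qquad I(t)=\langle g_0\circ\Theta_t^{-1},g_\sigma\rangle .
\]
Here $|I|\lesssim1$, $|W|\lesssim r^{-2}$ and $|W'|\lesssim r^{-3}$, and $W$ is supported in $[-2r,2r]$. Hence
\[
\Lambda(0,\sigma)=\int W(t)\fint_{-\Delta}^{\Delta}I(t+\tau)\,d\tau\,dt+O(\Delta r^{-2}).
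\]
Let $J_t$ be the Jacobian of $\Theta_t$. Then $I(t+\tau)=\langle g_0\circ\Psi_{t,\tau},\,J_t\cdot(g_\sigma\circ\Theta_t)\rangle$, and the second entry does not depend on $\tau$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{defE}
r|\Lambda(0,\sigma)|\lesssim\mathcal E+N^{-2},\qquad
\mathcal E^2=\fint_{-2r}^{2r}\bigg\|\fint_{-\Delta}^{\Delta}g_0\circ\Psi_{t,\tau}\,d\tau\bigg\|_2^2\,dt .
\end{equation}
It remains to prove that $\mathcal E\lesssim N^{-1/4}$.

To this end we approximate $\Psi_{t,\tau}$ by $\Phi_\tau-D_{t,\tau}$, where $\Phi_\tau$ does not depend on $t$ and $D_{t,\tau}$ is small. If $j=2$, we take $\Phi_\tau=\id$ and $D_{t,\tau}(z)=\tau w(t,z)$. If $j=3$, we take $\Phi_\tau z=z-\tau w(0,z)$ and
\begin{equation}\label{defD}
\begin{split}
D_{t,\tau}(z)={}&\tau\big(w(t,z)-w(0,z)\big)+t\big(\dot G(0,\Phi_\tau z,0)-\dot G(0,z,0)\big)\\
&+\big(G(0,\Phi_\tau z,0)-G(0,z,0)\big).
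\end{split}
\end{equation}

\begin{lemma}\label{approx}
For $|t|\le2r$ and $|\tau|\le\Delta$, we have $[\Phi_\tau]+\|D_{t,\tau}\|_{\lip}\lesssim r$, and
\[
\|D_{t,\tau}\|_\infty\lesssim\frac N\lambda,\qquad
\|\Psi_{t,\tau}-(\Phi_\tau-D_{t,\tau})\|_\infty\lesssim\frac1{N\lambda}.
\]
\end{lemma}

\begin{proof}
The Lipschitz bounds follow from \eqref{G}, Lemma \ref{geometry}(i) and $\Delta\le r$. So does the estimate $|D_{t,\tau}|\lesssim r^{j-2}|\sigma|\Delta=N/\lambda$. If $j=2$, then \eqref{implicit} shows that the error of approximation is $O(r|\sigma|\Delta)=O(rN/\lambda)$, and $r\le N^{-4}$.

Let $j=3$. By \eqref{G} and Taylor's formula, the function
\[
G(0,\cdot,t+\tau)-G(0,\cdot,0)-t\dot G(0,\cdot,0)
\]
has Lipschitz norm $O(r^2+\Delta)$. Since $|z^*-z|\lesssim|\sigma|\Delta$, we may replace $G(0,\cdot,t+\tau)$ in \eqref{implicit} by $G(0,\cdot,0)+t\dot G(0,\cdot,0)$, with an error $O((r^2+\Delta)|\sigma|\Delta)$. The latter function has Lipschitz norm $O(r)$. Also, \eqref{implicit} and Lemma \ref{geometry}(i) give $|z^*-\Phi_\tau z|\lesssim r|\sigma|\Delta$. So we may replace its argument $z^*$ by $\Phi_\tau z$, with an error $O(r^2|\sigma|\Delta)$. The right side of \eqref{implicit} has now become $\Phi_\tau z-D_{t,\tau}(z)$. By \eqref{defN} and \eqref{Delta}, the total error is at most a constant times
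\[
(r^2+\Delta)|\sigma|\Delta=\Big(r+\frac\Delta r\Big)\frac N\lambda\lesssim\frac1{N\lambda}.\qedhere
\]
\end{proof}

Next we localize to balls on which $\Psi_{t,\tau}$ acts like a translation. Put $\varrho=N^2/\lambda$. Let $\chi$ be a Schwartz function on $\R^m$ with $\|\chi\|_2=1$ and with $\widehat\chi$ supported in the unit ball, and put $\chi_\varrho(\zeta)=\varrho^{-m/2}\chi(\zeta/\varrho)$. By translation invariance in $z$,
\begin{equation}\label{E2}
\mathcal E^2=\fint_{-2r}^{2r}\iint\bigg|\fint_{-\Delta}^\Delta\chi_\varrho(\zeta)\,g_0\big(\Psi_{t,\tau}(z+\zeta)\big)\,d\tau\bigg|^2dz\,d\zeta\,dt .
\end{equation}
Define $h_{z,\tau}(\zeta)=\chi_\varrho(\zeta)\,g_0(\Phi_\tau z+\zeta)$. We claim that, for each fixed $t$ and $\tau$,
\begin{equation}\label{freeze}
\Big\|\chi_\varrho(\zeta)\,g_0\big(\Psi_{t,\tau}(z+\zeta)\big)-h_{z,\tau}\big(\zeta-D_{t,\tau}(z)\big)\Big\|_{L^2_{z,\zeta}}\lesssim N^{-1}.
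\end{equation}

To see this, fix $\zeta$ and consider the maps
\[
z\mapsto\Psi_{t,\tau}(z+\zeta)\qquad\text{and}\qquad z\mapsto\Phi_\tau z-D_{t,\tau}(z)+\zeta .
\]
Both satisfy $[\,\cdot\,]\lesssim r$. By Lemma \ref{approx} and the bound $[\Psi_{t,\tau}]\lesssim r$, they differ by $O(r|\zeta|+(N\lambda)^{-1})$. Since $\|\nabla g_0\|_2\lesssim\lambda$, Lemma \ref{basic}(ii) allows us to replace the first map by the second inside $g_0$, with an error $O(\lambda r|\zeta|+N^{-1})$ in $L^2_z$. After multiplication by $\chi_\varrho(\zeta)$, this error has norm $O(N^2r+N^{-1})=O(N^{-1})$ in $L^2_{z,\zeta}$. We must also shift the cutoff. As $|D_{t,\tau}|\lesssim\varrho/N$, we have
\[
|\chi_\varrho(\zeta)-\chi_\varrho(\zeta-D_{t,\tau}(z))|\lesssim N^{-1}\varrho^{-m/2}(1+|\zeta|/\varrho)^{-m}.
\]
Integrating first in $z$ and using Lemma \ref{basic}(i), we see that this too costs $O(N^{-1})$. This proves \eqref{freeze}.

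By \eqref{E2}, \eqref{freeze} and Plancherel's theorem in $\zeta$,
\begin{equation}\label{E3}
\mathcal E^2\lesssim N^{-2}+\iint\bigg(\fint_{-2r}^{2r}\bigg|\fint_{-\Delta}^\Delta\widehat h_{z,\tau}(\eta)\,e^{-i\eta\cdot D_{t,\tau}(z)}\,d\tau\bigg|^2dt\bigg)\,d\eta\,dz .
\end{equation}
For each $\tau$, Lemma \ref{basic}(i) gives $\iint|\widehat h_{z,\tau}(\eta)|^2\,d\eta\,dz\lesssim1$. The support of $\widehat h_{z,\tau}$ lies within distance $\varrho^{-1}=\lambda/N^2$ of that of $\widehat g_0$. Since $N$ is large, on this support we have
\begin{equation}\label{eta}
|\eta|\simeq|\eta\cdot\nu|\simeq\lambda .
\end{equation}
It therefore suffices to show that, for fixed $z$ and for $\eta$ as in \eqref{eta}, the expression in parentheses in \eqref{E3} is at most a constant times
\begin{equation}\label{last}
N^{-1/2}\fint_{-\Delta}^\Delta|\widehat h_{z,\tau}(\eta)|^2\,d\tau .
\end{equation}

Suppose that $j=2$. Then $h_{z,\tau}$ does not depend on $\tau$. For small $\eps$, Lemma \ref{geometry}(ii) and \eqref{eta} give $\Delta|\eta\cdot w(t,z)|\gtrsim\Delta\lambda|\sigma|=N$. So the average in $\tau$ of $e^{-i\tau\eta\cdot w(t,z)}$ is $O(N^{-1})$, which is more than we need.

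Suppose that $j=3$. Substitute $t=2ru$ and $\tau=\Delta v$, with $u,v\in[-1,1]$, and put
\[
\mu=2r\Delta\sigma\,\eta\cdot\nu,\qquad\text{so that}\qquad|\mu|\simeq r\Delta|\sigma|\lambda=N .
\]
The third term of \eqref{defD} does not depend on $t$, and we absorb it into $\widehat h_{z,\tau}(\eta)$ as a unimodular factor. The scalar product of the first two terms with $\eta$ equals
\[
\mu\big(uv+v\,a(u)+u\,b(v)\big),
\]
where
\begin{align*}
a(u)&=\mu^{-1}\Delta\ \eta\cdot\big(w(2ru,z)-w(0,z)-2ru\sigma\nu\big),\\
b(v)&=2\mu^{-1}r\ \eta\cdot\big(\dot G(0,z-\Delta v\,w(0,z),0)-\dot G(0,z,0)\big).
\end{align*}
We apply Lemma \ref{geometry}(ii) to $a$, and \eqref{G} together with $|w|\lesssim|\sigma|$ to $b$. This gives
\[
\|a\|_{\lip}+\|b\|_{\lip}\lesssim\eps\,\frac{r\Delta|\sigma|\lambda}{|\mu|}\lesssim\eps .
\]
For small $\eps$ both norms are at most $\eps_1$, and Lemma \ref{key} yields the bound \eqref{last}.

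In both cases $\mathcal E\lesssim N^{-1/4}$. By \eqref{defE} this proves \eqref{twoslice}, hence \eqref{adjoint}, and the proof of Lemma \ref{large} is complete.

\end{document}
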